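# The generic rank of large tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Abo–Ottaviani–Peterson conjecture on the dimensions of secant varieties of Segre varieties for every format $n_1\ge\dots\ge n_d$ in which $n_3\cdots n_d$ exceeds an absolute constant, and for every format with $d\ge200$. This determines the generic tensor rank of all these formats. For the balanced ones it also gives generic uniqueness and a finite condition number of the rank decomposition, at all but at most one of the subgeneric ranks.

## 1. Introduction

Let $V=V_1\otimes\dots\otimes V_d$, where $V_i=\mathbb C^{n_i}$, $d\ge3$ and $n_1\ge\dots\ge n_d\ge2$. Put $V'=V_2\otimes\dots\otimes V_d$ and $V''=V_3\otimes\dots\otimes V_d$. Let $\Pi,\Pi',\Pi''$ be the dimensions of $V,V',V''$, and set
$$m=\sum_{i\ge2}(n_i-1),\qquad D=n_1+m.$$
The closure $\sigma_r\subset V$ of the set of tensors of rank at most $r$ satisfies $\dim\sigma_r\le\min(rD,\Pi)$. The format is *nondefective* if equality holds for every $r$.

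The dimension of $\sigma_r$ is the generic rank of Terracini's matrix, the Jacobian of the map from factor vectors to tensors. Vannieuwenhoven [V] showed that the condition number of a robustly unique rank decomposition is the reciprocal of the $rD$-th singular value of this matrix. To apply this to generic tensors, he relies on two conjectures: nondefectivity [AOP] and generic uniqueness [COV].

A format is *balanced* if $n_1\le\Pi'-m+1$. Unbalanced formats are completely understood, and their generic rank is $\min(n_1,\Pi')$ [AOP, §4].

**Conjecture** [AOP]. *A balanced format is nondefective unless it is $(4,4,3)$, $(n,n,3)$ with $n$ odd, or $(n,n,2,2)$.*

This is the analogue for general tensors of the Alexander–Hirschowitz theorem [AH]. Friedland [F] states the corresponding conjecture on the generic rank for $d=3$.

**Previous results.** Strassen [S] and Lickteig [L] settled special three-factor families, including $(n,n,n)$. Catalisano, Geramita and Gimigliano [CGG] proved that $(2,\dots,2)$ is nondefective for $d\ge5$. The paper [AOP] treats $r\le6$, and most ranks for $(n,\dots,n)$. Subgeneric ranks have been checked by computer for $\Pi\le15000$ [COV]. For arbitrary formats, the best result I know is due to Taveira Blomenhofer and Casarotti [BC]: $\sigma_r$ has the expected dimension when $|r-\Pi/D|\ge D$. This leaves open the critical ranks, and hence the generic rank.

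**Theorem 1.** *There is an absolute constant $C$ such that every balanced format with $n_3\cdots n_d\ge C$ is nondefective. Every balanced format with $d\ge200$ is nondefective.*

No divisibility condition or bound on the ratios $n_i/n_j$ is needed. For three-way tensors, the only hypothesis is that the smallest dimension is at least $C$.

**Corollary 2.** *For the formats in Theorem 1:*

1. *The generic rank is $\lceil\Pi/D\rceil$.*
2. *If $r\le\Pi/D$, Terracini's matrix has rank $rD$ at almost every real or complex $r$-term decomposition.*
3. *If $r\le\Pi/D-1$, a general complex tensor of rank $r$ has a unique rank decomposition, and its condition number is finite.*

*Proof.* Parts 1 and 2 are immediate. Massarenti and Mella [MM, Theorem 1.5] prove that a variety with nondegenerate Gauss map is $r$-identifiable if $\dim\sigma_{r+1}=(r+1)D$. The Gauss map of a Segre variety is injective, so part 3 follows. ∎

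Part 3 proves the conjecture of [COV] for these formats, except at the single rank $\lfloor\Pi/D\rfloor$ when $D\nmid\Pi$. The constant $C$ is effective but very large. I do not settle the formats with $n_3\cdots n_d<C$, which include all the conjectured exceptions.

### Plan of the proof

For a rank-one tensor $p=\bigotimes v_i$ in any tensor product, write
$$T_p=\sum_i v_1\otimes\dots\otimes V_i\otimes\dots\otimes v_d$$
for its tangent space. By Terracini's lemma, $\dim\sigma_r$ is the largest dimension of a sum of $r$ tangent spaces. Put $s=\Pi'/D$. It suffices to treat
$$r\in\{\lfloor n_1s\rfloor,\lceil n_1s\rceil\},$$
and we fix such an $r$ throughout. We prove three statements.

**Proposition A.** *If $s\ge10^7d^7$, the format is nondefective.*

**Proposition B.** *If $d\ge200$ and $1\le s\le10^7d^7$, the format is nondefective.*

**Proposition C.** *For every $s_0$ there is $N(s_0)$ such that the format is nondefective whenever $1\le s\le s_0$ and $n_3\ge N(s_0)$.*

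The only balanced formats with $s<1$ have $D=\Pi'+1$, so that $r\in\{n_1-1,n_1\}$. For these, take points $e_i\otimes y_i$ with distinct basis vectors $e_i$ and general $y_i$. Each occupied slice $e_i\otimes V'$ receives $T_{y_i}$ and $r-1$ general rank-one tensors, and is filled. An unoccupied slice receives $r$ independent vectors. This gives the expected dimension. Theorem 1 therefore follows from the propositions, with $C=N(10^7\cdot200^7)^{197}$.

The classical method [S, L, AOP] distributes points among slices and loses dimensions through rounding. We remove this loss in two ways. When $s$ is large, configurations called *valves* move prescribed numbers of dimensions between slices. When $s$ is small, we degenerate to vector bundles on an elliptic curve, where semistable bundles exist with every rational slope.

## 2. Four lemmas

Let $G=\prod GL(V_i)$, with Lie algebra $\mathfrak g$. Call a subspace of $V$ *$k$-attainable* if it is spanned by a limit of tuples of vectors, each tuple lying in a sum of $k$ tangent spaces. Its dimension is then at most $\dim\sigma_k$.

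The first lemma is a first-order degeneration, in the spirit of [AH] and [Dr].

**Lemma 3 (pushing).** *Let $L_i\subset V$ be subspaces and $\xi_i\in\mathfrak g$. Every tuple in*
$$L=\sum_iL_i+\sum_{i<j}(\xi_i-\xi_j)(L_i\cap L_j)$$
*is a limit, as $\epsilon\to0$, of tuples in $\sum_i e^{\epsilon\xi_i}L_i$. In particular, if each $L_i$ is $k_i$-attainable, then $L$ is $(\sum k_i)$-attainable.*

*Proof.* Use $e^{\epsilon\xi_i}v$ for $v\in L_i$, and $(e^{\epsilon\xi_i}v-e^{\epsilon\xi_j}v)/\epsilon$ for $v\in L_i\cap L_j$. ∎

Adding a general rank-one tensor to a proper subspace increases its dimension. We also need a variant.

**Lemma 4.** *Let $L\subset V_2\otimes V''$ have codimension at least $k\Pi''$. There is a dense open set $\mathcal U$ of rank-one tensors in $V''$ with the following property. For any $w_1,\dots,w_k\in\mathcal U$, possibly repeated, and general $b_i\in V_2$, the $b_i\otimes w_i$ are independent modulo $L$.*

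*Proof.* Let $\mathcal U$ be the set where the image of $V_2\otimes w$ modulo $L$ has maximal dimension. This dimension is at least $k$, because $V''$ has a basis of rank-one tensors. Choose the $b_i$ successively. ∎

The next lemma extends the stationarity argument of Ådlandsvik, Nenashev and [BC] to several types of subspace.

**Lemma 5.** *Let $U$ be an irreducible representation of $G$, and let $A_1,\dots,A_h\subset U$ have dimension at most $g$. If $\sum k_i\dim A_i+hg^2\le\dim U$, then the sum of $k_i$ general translates of each $A_i$ is direct.*

*Proof.* Otherwise some member $A$ of the family meets the sum of the others. Enlarge the family of the others $g$ times, each time adding one general translate of every type. The dimension of the intersection with $A$ stays in $[1,g]$, so at some step it does not grow.

Let $L$ be the sum before that step. Adding a general translate of any type leaves $K=A\cap L\ne0$ unchanged. Hence so does replacing one summand by a new general translate of the same type. Replacing all summands in turn shows that this fixed $K$ lies in a general such $L$. The same then holds for each translate of $K$. Finitely many translates span $U$, so $L=U$. But $\dim L<\sum k_i\dim A_i+hg^2$, a contradiction. ∎

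**Lemma 6.** *Let $W_1,\dots,W_t$ span $W$, and suppose that $\dim\sum_{i\in J}W_i$ depends only on $|J|$. Let $g_1,\dots,g_t\ge0$ be integers differing pairwise by at most one. Then $g_i$ general vectors from each $W_i$ span a space of dimension $\min(\sum g_i,\dim W)$.*

*Proof.* By adding or deleting vectors, assume $\sum g_i=\dim W$. The increments of $j\mapsto\dim(W_1+\dots+W_j)$ are nonincreasing integers, by submodularity and symmetry. Hence $\dim\sum_JW_i\ge\sum_Jg_i$ for every $J$. By Rado's theorem [R], these inequalities guarantee an independent choice. ∎

## 3. Proof of Proposition A

In this section $n=n_1$ and $s\ge10^7d^7$. Note that $D\le dn$ and $\Pi''\ge2s$. Moreover $\Pi''-2s=\Pi''(D-2n_2)/D\ge\Pi''/(dn)\ge2/n$, so
$$2r/n\le\Pi''.\tag{1}$$

### 3.1. Slices and units

Let $e_l$, $l\in\mathbb Z/n$, be a basis of $V_1$, and define $P\in\operatorname{End}(V_1)$ by $Pe_l=e_{l+1}$. *Slice $l$* is $e_l\otimes V'$.

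A *unit* consists of $k$ rank-one *base points*, of which $k_l$ lie in slice $l$, and of subspaces $M_l\subset V'$, its *pieces*. We require that $\bigoplus e_l\otimes M_l$ is $k$-attainable and that
$$\dim M_l=k+mk_l-\tau_l+\tau_{l-1}.$$
We say that the unit *sends* $\tau_l$ from slice $l$. A single point $e_l\otimes y$ is a unit that sends nothing: its pieces are $T_y$ in slice $l$ and $\langle y\rangle$ elsewhere. We call it an *ordinary point*.

Define
$$s_l=\Big\lceil\frac{lr}n\Big\rceil-\Big\lceil\frac{(l-1)r}n\Big\rceil,\qquad t_l=m\Big\lceil\frac{lr}n\Big\rceil-\Big\lceil\frac{lrm}n\Big\rceil,\qquad\Lambda_l=r+ms_l-t_l+t_{l-1}.$$
These are periodic in $l$, with $\sum s_l=r$, $|s_l-s|<2$ and $0\le t_l<m$. The $\Lambda_l$ sum to $rD$, and each is the floor or the ceiling of $rD/n$. Thus they are all at most $\Pi'$ or all at least $\Pi'$, and $\Lambda_l\le\Pi'+d$.

It therefore suffices to construct an $r$-attainable space $\bigoplus e_l\otimes L_l$ with
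$$\dim L_l\ge\min(\Lambda_l,\Pi')\quad\text{for every }l.\tag{2}$$
Each unit will depend on its own general vectors. Since (2) is an open condition on these vectors, we may verify it by a different specialization for each $l$.

### 3.2. The case $n_2<10d$

Here $d\ge4$ and $m<10d^2$. The case $n=2$ is [CGG], so assume $n\ge3$. For $i,j,k\in\{0,1\}$, put $y_{ijk}=v_2^i\otimes v_3^j\otimes v_4^k\otimes v_5\otimes\dots\otimes v_d$ with general factors. Take the base points
$$e_l\otimes y_{000},\qquad e_{l-1}\otimes y_{100},\qquad e_l\otimes y_{111}.$$
The first two tangent spaces share $e_l\otimes y_{100}$ and $e_{l-1}\otimes y_{000}$. Pushing by $v_3^0\mapsto v_3^1$ adjoins $e_l\otimes y_{110}$ and $e_{l-1}\otimes y_{010}$. The first of these lies in the third tangent space, so pushing by $P$ adjoins $e_{l+1}\otimes y_{110}$.

With $R=\langle y_{000},y_{100},y_{111}\rangle$, we obtain the pieces
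$$M_{l-1}=T_{y_{100}}+\langle y_{010},y_{111}\rangle,\qquad M_l=T_{y_{000}}+T_{y_{111}},\qquad M_{l+1}=R+\langle y_{110}\rangle,$$
and $R$ elsewhere. Their dimensions are $m+3$, $2m+2$, $4$ and $3$. This unit sends $1$ from slice $l$.

Use $t_l$ such units for each $l$, and add ordinary points until slice $l$ has $s_l$ base points. The dimensions of the pieces in slice $l$ sum to $\Lambda_l$. At least $s-2-3m>5(2m+2)^2+d$ of these pieces are lines from ordinary points. The others are general translates of five subspaces of dimension at most $2m+2$, so they are independent by Lemma 5. Adding the lines gives (2).

### 3.3. Valves

From now on $n_2\ge10d$. Put
$$u=\lfloor n_2/(10d)\rfloor,\qquad\kappa=40d^2,\qquad\alpha=9\kappa.$$
Then $u\kappa\ge2m$.

Let $S,H\subset\mathbb Z/n$ be disjoint, with $1\le|S|\le u$ and $2|S|+|H|=3u$. Assume that $S\cup H$ contains no two consecutive elements. Fix a linear order $\prec$ on $S\cup H$.

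Choose general vectors $b_j$ ($j\in S\cup H$) and $b'_j$ ($j\in S$) in $V_2$, called *rows*. Choose general $c,c',c''\in V_3$, called *columns*, and a general rank-one $v\in V_4\otimes\dots\otimes V_d$. Put $w=c\otimes v$, $w'=c'\otimes v$ and $w''=c''\otimes v$. If $n_3=2$, instead obtain $w''$ from $w$ by replacing its $V_4$-factor with a general vector. In either case $w,w',w''$ are independent elements of $T_w$.

The *valve* has the $3u$ base points
$$e_j\otimes b_j\otimes w\quad(j\in S\cup H),\qquad e_j\otimes b'_j\otimes w'\quad(j\in S).$$
Let $R$ be the span of their $V'$-factors. For distinct $i,j\in S\cup H$, put $w_{ij}=w'$ if the later of $i,j$ lies in $S$, and $w_{ij}=w''$ otherwise. For $l\in S$, let $X_l$ be spanned by
$$b_j\otimes w'\quad(j\in S,\text{ or }j\in H\text{ with }j\prec l),\qquad b'_j\otimes w\quad(j\in S).$$

**Lemma 7.** *The valve is a unit with pieces*
$$M_l=\begin{cases}T_{b_l\otimes w}+T_{b'_l\otimes w'}+\langle b_j\otimes w'':j\in H,\ j\succ l\rangle,&l\in S,\\ T_{b_l\otimes w}+\langle b_j\otimes w_{lj}:j\ne l\rangle+\langle b'_j\otimes w':j\in S\rangle,&l\in H,\\ R+X_{l-1},&l\in S+1,\\ R,&\text{otherwise.}\end{cases}$$
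*It sends $\tau_l=\dim X_l$ from each $l\in S$, and nothing from other slices. By choosing $\prec$, the $\tau_l$ can be made arbitrary integers in $[2u,3u]$.*

*Proof.* Add the first family of base points in the order $\prec$. When $j$ is added, its tangent space shares $e_i\otimes b_j\otimes w$ and $e_j\otimes b_i\otimes w$ with that of each $i\prec j$. Push by $w\mapsto w'$ if $j\in S$, and by $w\mapsto w''$ otherwise. The resulting attainable space $A$ contains these tangent spaces and all $e_i\otimes b_j\otimes w_{ij}$.

In the same way, the second family gives a space $B$ containing its tangent spaces and all $e_i\otimes b'_j\otimes w$ with $i,j\in S$. For $l\in S$, the space $A$ contains $e_l\otimes V_2\otimes w$, and $B$ contains $e_l\otimes V_2\otimes w'$. Hence $e_l\otimes X_l\subset A\cap B$. Pushing by $P$ adjoins $e_{l+1}\otimes X_l$, which proves attainability.

We have $\tau_l=2|S|+|\{j\in H:j\prec l\}|$, which proves the last assertion. The two tangent spaces in the first case meet in dimension two. The four dimensions are therefore $3u+2m-\tau_l$, $3u+m$, $3u+\tau_{l-1}$ and $3u$, as required. ∎

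### 3.4. Installing the valves

For every $a\in[0,n)$ congruent to $0$ or $1$ modulo $2u$, install one valve. Its set $S$ consists of those numbers $a,a+2,\dots,a+2u-2$ that are less than $n$. Its set $H$ consists of the next $3u-2|S|$ terms of the progression, taken modulo $n$. The sets $S$ partition $\mathbb Z/n$. Repeat this installation $\kappa$ times.

Call a valve *active* at $l$ if $l$ or $l-1$ lies in $S\cup H$. This implies $l\in[a,a+6u)$ modulo $n$, which holds for at most eight values of $a$. Each slice therefore has at most $\alpha$ active valves and at most $\alpha$ base points from valves. The total sent from each slice can be prescribed independently in $[2u\kappa,3u\kappa]$.

Add ordinary points until slice $l$ has $s_l$ base points. We also call the $V_2$- and $V_3$-factors of an ordinary point its row and column.

**If $d\ge4$,** let the valves send $2u\kappa+t_l$ from slice $l$, and let $L_l$ be the sum of the pieces. Their dimensions sum to $\Lambda_l$.

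**If $d=3$,** tangent spaces in one slice always meet. For base points $e_l\otimes b\otimes c$ and $e_l\otimes\tilde b\otimes\tilde c$ of different units, both units contain $e_l\otimes b\otimes\tilde c$. There are $x_l=s_l(s_l-1)-2\kappa$ such *crossings*. Apply Lemma 3 with $\xi_i=iP$ on the $i$th unit to adjoin them to slice $l+1$. Let $L_l$ be spanned by the pieces and the crossings from slice $l-1$.

By (1), the $x_l$ differ by at most $n_3\le m$. We can thus let the valves send $2u\kappa+t_l+\max_jx_j-x_l$. The expected dimension of $L_l$ is the sum of the dimensions of its pieces, minus $x_l$, plus $x_{l-1}$. This is again $\Lambda_l$.

In both cases, define the *core* of $L_l$ by removing the inactive valves and the lines of ordinary points from other slices. When $d=3$, keep the lines from slice $l-1$. The number of lines removed is at least
$$(n-2)(s-2-\alpha)\ge0.9\,\Pi'/d\ge3u\Pi''+d.$$
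Hence everything other than these lines spans a space of codimension at least $3u\Pi''$.

Suppose that the core has its expected dimension. Lemma 4 lets us restore the inactive valves one at a time, each adding $3u$ dimensions. Restoring the lines then gives (2). It remains to treat the core.

### 3.5. The core for $d=3$

A *cell* is the tensor product of a row and a column.

**Lemma 8.** *In $V_2\otimes V_3$, take $k$ general tangent spaces and a set of distinct cells formed from further general rows and columns. Suppose that there are $k'$ exceptional rows, each occurring in at most $k'$ cells. Suppose that every other row belongs to one of at most $\alpha$ valves, and occurs in at most two cells, using only columns of its own valve. If*
$$k+k'+3u\le n_2,\qquad k+\max(k',2\alpha)\le n_3,$$
*then the span has dimension $k(n_2+n_3-k)$ plus the number of cells.*

*Proof.* The quotient by the tangent spaces is $\mathbb C^{n_2-k}\otimes\mathbb C^{n_3-k}$. Specialize the exceptional rows to distinct basis vectors. Reserve $3u$ further basis vectors, and send the remaining rows of each valve injectively to these. Each basis vector is now paired with at most $\max(k',2\alpha)$ distinct general columns, and these are independent. ∎

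Apply this with $k=s_l$ and $k'=s_{l-1}\ge2\alpha$. The exceptional rows are those of the base points in slice $l-1$. No unit has base points in both $l-1$ and $l$. By Lemma 7, the cells of the core are therefore distinct, avoid the rows and columns of the base points in slice $l$, and have the required form.

By (1), $k+k'\le\lceil2r/n\rceil\le n_3$. Since $D\ge3n_3-2$ and $n_3$ is large,
$$2n_2n_3/D+4+3u\le0.7n_2+4+0.1n_2\le n_2.\tag{3}$$
As $k+k'\le2s+4$, Lemma 8 applies. The dimension it gives is the expected one, because $k(n_2+n_3-k)=k(m+1)-2\kappa-x_l$.

### 3.6. The core for $d\ge4$

Put $k=s_l$, $\Omega=n_4\cdots n_d$ and $D''=1+\sum_{i\ge3}(n_i-1)$.

In the first two cases below, specialize all rows to basis vectors of $V_2$. Keep the rows of each valve distinct, and distribute the rows of the $k$ base points evenly. Every piece keeps its dimension and splits according to this basis. Over each basis vector we must prove the independence of the following subspaces of $V''$, each coming from a different unit:

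- at most $h=\lceil k/n_2\rceil$ tangent spaces;
- at most $\alpha$ subspaces, each contained in some $\langle w,w',w''\rangle\subset T_w$;
- at most $k$ general rank-one lines.

**Case 1: $n_3\le7\alpha$.** Then $D''\le2520d^3$. Enlarge the subspaces of the second kind to tangent spaces. By Lemma 5, it suffices that $(h+\alpha+D'')D''+k\le\Pi''$. The left side is at most
$$\frac{s(D''+n_2)}{n_2}+(2+\alpha+D'')D''+2\le\Big(1-\frac1{2d}\Big)\Pi''+9\cdot10^6d^6\le\Pi''.$$
Here we used $D''+n_2=D-n+2$ and $\Pi''\ge2\cdot10^7d^7$.

**Case 2: $n_3>7\alpha$ and $2k>\Pi''$.** By (1), $\Pi''$ is odd and $k=(\Pi''+1)/2$. In particular $\Omega\ge3$. From $2s+4>\Pi''$ we get $s<4n_2/(D-2n_2)\le4n_2/(n_3-1)$. Thus $h=1$.

Let $T_{c\otimes v}$ be the tangent space, if there is one. It maps to zero in $(V_3/c)\otimes((V_4\otimes\dots\otimes V_d)/v)$. The subspaces of the second kind remain independent there, since $3\alpha<n_3$. The lines can then be added, because
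$$D''+3\alpha+k\le n_3+\Omega+3\alpha+(\Pi''+1)/2\le\Pi''.$$

**Case 3: $n_3>7\alpha$ and $2k\le\Pi''$.** Now keep the rows general. Number the monomial basis of $V_4\otimes\dots\otimes V_d$ as $f_\omega$, $\omega\in\mathbb Z/\Omega$, so that consecutive elements differ in exactly one factor (a cyclic Gray code). Call $V_2\otimes V_3\otimes f_\omega$ *plane $\omega$*. Two planes are *neighbours* if their monomials differ in exactly one factor. Put
$$\beta=\max(k/\Omega,2),\qquad\beta_\omega=\lceil\omega\beta\rceil-\lceil(\omega-1)\beta\rceil.$$
Then $2\beta\le n_3$ and $\lceil\beta\rceil\le n_2n_3/D+2$.

Specialize the factor $v$ of every unit to some $f_\omega$, so that plane $\omega$ has $k_\omega\le\beta_\omega$ of the $k$ base points. This is possible: the $\kappa$ valves with two base points in slice $l$ can be placed first, as $\sum\lfloor\beta_\omega/2\rfloor\ge k/3\ge\kappa$. If $k\ge2\Omega$, then $k_\omega=\beta_\omega$ for all $\omega$.

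Apply Lemma 3 in $V'$. On the $i$th unit of plane $\omega$ use $i\xi_\omega$, where $\xi_\omega\in\mathfrak g$ takes $f_\omega$ to $f_{\omega+1}$. This adjoins the crossings of each plane to the next plane, compensating exactly for the dimensions lost to them. It suffices to show that every plane now has its expected dimension.

Plane $\omega$ contains its own $k_\omega$ tangent spaces, the cells of its valves, the crossings from plane $\omega-1$, and one cell for each base point in a neighbouring plane. First omit the cells from neighbours other than $\omega-1$. Lemma 8 applies to the rest, with $k_\omega$ and $k_{\omega-1}$. Its inequalities follow from (3), from $k_\omega+k_{\omega-1}\le\lceil2\beta\rceil\le n_3$, and from $n_3>7\alpha$.

The omitted cells are general rank-one matrices. They are independent of the rest if the total expected dimension is at most $n_2n_3$. Since $k_{\omega-1}(k_{\omega-1}-1)-k_\omega(k_\omega-1)\le n_3$, this total is at most
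$$\lceil\beta\rceil(m+1)+6u\alpha+n_3\le\Big(1-\frac1{2d}\Big)n_2n_3+219dn_2\le n_2n_3.$$
This proves Proposition A. ∎

## 4. Blocks and elliptic scrolls

Assume now that $s\ge1$, and put $q=\Pi'-r$. Then $m\le q<ms+1$, and $rD\le\Pi$ is equivalent to $rm\le n_1q$. Let $Y=\prod_{i\ge2}\mathbb PV_i$. We call elements of $V'^*$ *forms*.

### 4.1. Blocks

For a positive integer $n$, let $B(n)$ be the following statement.

> For $t=\lfloor nq/m\rfloor$ and $t=\lceil nq/m\rceil$ we have $t\le r$. Moreover, there are $y_1,\dots,y_r\in Y$ and $a_1,\dots,a_t\in\mathbb C^n$ such that the space of $n$-tuples of forms $F$ satisfying
> $$F(y_i)=0\quad(i\le r),\qquad(a_i\cdot F)|_{T_{y_i}}=0\quad(i\le t)\tag{4}$$
> has dimension at most $\max(0,nq-tm)$.

This says that the $nr+tm$ conditions have maximal rank, which then holds for general data. Note that $t\ge n$.

Suppose $V_1$ is split into blocks of dimensions $n^{(j)}$, each satisfying $B(n^{(j)})$, and that $m\mid n^{(j)}q$ for all but at most one $j$. Then $\sigma_r$ has the expected dimension. Indeed, if $rm\le n_1q$, choose $t_j\le\lfloor n^{(j)}q/m\rfloor$ with sum $r$. Otherwise choose $t_j\ge\lceil n^{(j)}q/m\rceil$ with sum $r$. Put the first factors of $t_j$ points in block $j$. The conditions split into systems (4), which are all independent in the first case and all have only the zero solution in the second.

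### 4.2. Bundles

Let $E$ be an elliptic curve. Write $\mu_{\min}$ and $\mu_{\max}$ for the extreme Harder–Narasimhan slopes of a vector bundle. We use the following standard facts.

**(E1)** Semistable bundles exist in every rank and degree [At]. Semistability is open in families, and $\mu_{\max}$ is upper semicontinuous.

**(E2)** We have $h^0-h^1=\deg$. If $\mu_{\max}(\mathcal F)<\mu_{\min}(\mathcal F')$, then $\operatorname{Hom}(\mathcal F',\mathcal F)=0$, and by Serre duality $H^1(\mathcal F^*\otimes\mathcal F')=0$.

**(E3)** If $\mu_{\max}(\mathcal F)+1<\mu_{\min}(\mathcal F')$, then (E2) shows that $\mathcal F^*\otimes\mathcal F'$ is globally generated. If the ranks are equal, Bertini's theorem shows that a general map $\mathcal F\to\mathcal F'$ is injective, with reduced determinant divisor avoiding any given finite set.

A point of the *scroll* of a bundle $\mathcal E$ is a pair $(z,[\lambda])$ with $0\ne\lambda\in\mathcal E_z^*$. Facts (E1) and (E3) imply:

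**(E4)** The subsheaf of sections killed by general scroll points is semistable, provided that its slope is less than $\mu_{\min}(\mathcal E)-1$.

In particular, for general $z_i\in E$ and $a_i\in\mathbb C^n$, the bundle
$$\mathcal A=\ker\Big(\mathcal O^n\xrightarrow{(a_i)}\bigoplus_{i\le t}\mathbb C_{z_i}\Big)$$
is semistable of degree $-t$ when $t>n$. This also holds when $t=n$, since then $\mathcal A=\bigoplus\mathcal O(-z_i)$.

### 4.3. The scroll problem

In a local trivialization, a section $f$ of $\mathcal E$ defines the function $(z,x)\mapsto(1,x)\cdot f(z)$ on a chart of the scroll. Given scroll points and $a_1,\dots,a_t$, the *scroll problem* is the analogue of (4). It asks for $F\in H^0(\mathcal E)^n$ vanishing at all the points, such that $a_i\cdot F$ has zero differential at the $i$th point for $i\le t$.

Suppose that the points over each $z$ are linearly independent. Let $\mathcal B\subset\mathcal E$ be the subsheaf of sections killed by all of them. Let the $i$th point be $(z_i,[\lambda_0])$, and let $\lambda_1,\dots,\lambda_{g_i}$ give the other points over $z_i$. Choose a local parameter $\zeta$, and a frame $\varepsilon_0,\varepsilon_1,\dots$ whose dual frame begins with these functionals at $z_i$. Then $\mathcal B$ has the frame $\zeta\varepsilon_0,\dots,\zeta\varepsilon_{g_i},\varepsilon_{g_i+1},\dots$.

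A section has zero differential at the $i$th point when it vanishes in $\mathcal E_{z_i}$ and its $\varepsilon_0$-coefficient vanishes twice. Thus the solutions of the scroll problem are exactly the $F\in H^0(\mathcal B)^n$ with
$$(a_i\cdot F)(z_i)\in\Xi_i:=\langle\zeta\varepsilon_1,\dots,\zeta\varepsilon_{g_i}\rangle\subset\mathcal B_{z_i}\qquad(i\le t).\tag{5}$$
If all $g_i=0$, the solution space is $H^0(\mathcal A\otimes\mathcal B)$.

## 5. Proof of Proposition B

For an elliptic curve $E\subset Y$, let $L=\mathcal O(1,\dots,1)|_E$ and $\mathcal N=N^*_{E/Y}\otimes L$. Let $I$ be the space of forms vanishing on $E$.

**Lemma 9.** *If $d\ge200$, there is an elliptic curve $E\subset Y$ such that restriction $V'^*\to H^0(L)$ and differentiation $I\to H^0(\mathcal N)$ are surjective, and $\mu_{\min}(L\oplus\mathcal N)\ge(4/3)^{d-7}$.*

*Proof.* Take a smooth curve $E$ of bidegree $(2,2)$ on $Q=\mathbb P^1\times\mathbb P^1\subset\mathbb P^3$. Embed it diagonally in $Q\times Q\subset Y_0=\mathbb PV_2\times\dots\times\mathbb PV_5$. Define $L_0,\mathcal N_0,I_0$ accordingly, so that $\deg L_0=8$.

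The curve $E\subset\mathbb P^3$ is a complete intersection of two quadrics. Hence multilinear forms surject onto $H^0(L_0)$. They also cut out $E\subset Q\times Q$ as a scheme: use the polarizations of the quadrics and the equations of the diagonal. Consequently $\mathcal N_0$ is the direct sum of a bundle of rank $3$ and degree $8$, coming from $Q\times Q$, and of line bundles of degree $6$. Each summand is generated by its own subspace of $I_0$.

The kernel of each of these evaluation maps is a subbundle of a trivial bundle and has degree at least $-8$. So it has $\mu_{\min}\ge-8$. By (E2), for a line bundle $M$,
$$I_0\otimes H^0(M)\to H^0(\mathcal N_0M)\ \text{ is surjective if }\deg M>8.\tag{6}$$

Put $k=d-5$, $\Delta_0=0$, $\delta_j=\max(2,\lfloor\Delta_{j-1}/3\rfloor)$ and $\Delta_j=\Delta_{j-1}+\delta_j$. For $1\le j\le k$, choose a line bundle $M_j$ of degree $\delta_j$, with $M_1\not\cong M_2$. Map $E$ onto a line in $\mathbb PV_{j+5}$ by a base-point-free pencil $P_j\subset H^0(M_j)$. The kernel of $V_{j+5}^*\otimes\mathcal O\to M_j$ is $\mathcal K_j=M_j^{-1}\oplus\mathcal O^{n_{j+5}-2}$.

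Let $L_j,\mathcal N_j,I_j$ refer to the embedding after $j$ factors have been added. We use the pencil trick: $H^0(\mathcal F)P_j=H^0(\mathcal FM_j)$ whenever $H^1(\mathcal FM_j^{-1})=0$. It shows that forms surject onto each $H^0(L_j)$. We therefore have compatible exact sequences
$$0\to I_{j-1}\otimes V_{j+5}^*\to I_j\to H^0(\mathcal K_jL_{j-1})\to0,$$
$$0\to\mathcal N_{j-1}M_j\to\mathcal N_j\to\mathcal K_jL_{j-1}\to0.$$
Thus $\mathcal N$ is filtered with quotients $\mathcal N_0M_1\cdots M_k$ and $\mathcal K_jLM_j^{-1}$. In the sections of these quotients, the image of $I$ supplies $I_0P_1\cdots P_k$ and $H^0(\mathcal K_jL_{j-1})P_{j+1}\cdots P_k$, respectively.

These are the full spaces of sections. For the first, the pencil trick gives $P_1\cdots P_k=H^0(M_1\cdots M_k)$, and (6) applies. For the others, multiplication by $P_i$ with $i>j$ is applied to line bundles of degree at least $8+\Delta_{i-1}-2\delta_j>\delta_i$. Hence $I\to H^0(\mathcal N)$ is surjective.

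All the quotients, and $L$, have $\mu_{\min}\ge\Delta_k/2$, because $\mathcal N_0$ is globally generated and $\delta_k\le\Delta_k/4$. Finally, $\Delta_2=4$ and $\Delta_j-2\ge\frac43(\Delta_{j-1}-2)$ give $\Delta_k/2\ge(4/3)^{d-7}$. ∎

Put $\mathcal E=L\oplus\mathcal N$, of rank $m$ and degree $e$. For $d\ge200$ we have $(4/3)^{d-7}>2\cdot10^7d^7+3$. Hence $\mu_{\min}(\mathcal E)>2q/m+1$ and $e>2q+m$.

Split $V_1$ into blocks of size $m_0=m/\gcd(m,q)$ and at most one smaller block. It suffices to prove $B(n)$ for $n\le m_0$. Then $t\le q$.

The forms singular along $E$ make up a space of dimension $\Pi'-e$. Choose $\Pi'-e$ of the points $y_i$ with $i>t$ generally. The forms vanishing at them make up a complement $\mathcal W$ of that space. Write $\mathcal W=\mathcal W_0\oplus\mathcal W_1$, where $\mathcal W_1=\mathcal W\cap I\cong H^0(\mathcal N)$ and $\mathcal W_0\cong H^0(L)$.

There remain $e-q>t+m$ points. Take analytic coordinates $(z,x)$ on $Y$ with $E=\{x=0\}$, trivialize $\mathcal O(1,\dots,1)$, and put these points at $(z_i,\epsilon x_i)$. Write $F=F_0+\epsilon^{-1}F_1$ with $F_j\in\mathcal W_j^n$. As $\epsilon\to0$,
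$$F(z,\epsilon x)\longrightarrow F_0(z,0)+x\cdot\partial_xF_1(z,0),$$
together with its derivatives. So (4) tends to the scroll problem for $\mathcal E$ at general points.

The limiting solution space is $H^0(\mathcal A\otimes\mathcal B)$, where $\mathcal B$ has rank $m$ and degree $q$. Both bundles are semistable by (E4). If $nq\ne tm$, (E2) gives the dimension $\max(0,nq-tm)$.

If $nq=tm$, then $n=m_0$ is coprime to $t$, so $\mathcal A$ is stable. A nonzero solution would make $\mathcal A^*$ one of the at most $m$ Jordan–Hölder factors of $\mathcal B$. Now $\det\mathcal A^*=\mathcal O(z_1+\dots+z_t)$. Exchanging the $t$-th point with a later one leaves $\mathcal B$ unchanged, and yields more than $m$ different determinants. Some choice therefore has only the zero solution.

By semicontinuity, $B(n)$ holds. This proves Proposition B. ∎

## 6. Proof of Proposition C

With few factors, a scroll will account for all but a bounded number of the tangent directions. We treat the remaining directions separately, and then transfer the rounding error between the two systems.

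Choose an integer $\delta$ large in terms of $s_0$, and assume that $n_3$ is large in terms of $\delta$. Then $D\ge n_2\Pi''/s_0\ge2m$, so $n_1\ge m$. Using blocks of size $m$ and one block of size in $[m,2m)$, it suffices to prove $B(n)$ for $m\le n<2m$.

### 6.1. Set-up

Write $V_i=U_i\oplus U'_i$, with $\dim U_2=\dim U_3=\delta$ and $U_i=\langle v_i\rangle$ for $i\ge4$. Take a line bundle $M$ of degree $\delta$ on an elliptic curve $E$, and identify $U_2^*=U_3^*=H^0(M)$. Let $b(z)\in U_2$ and $c(z)\in U_3$ parametrize the two copies of $E$ over an open set where $M$ is trivial. For $x\in\bigoplus_{i\ge2}U'_i$, put
$$y(z,x)=(b(z)+x^{(2)})\otimes(c(z)+x^{(3)})\otimes\bigotimes_{i\ge4}(v_i+x^{(i)}).$$
We omit the factor $v_4\otimes\dots\otimes v_d$ from the notation. Set $k=2\delta-3$ and $\rho=m-k$.

Keeping the terms of degree at most one in $x$ defines a map $\pi:V'^*\to H^0(\mathcal E)$. Here $\mathcal E$ is a direct sum of $\rho$ line bundles, each equal to $M$ or $M^2$. The map $\pi$ is surjective, because elliptic normal curves are projectively normal. Put $e=\deg\mathcal E\ge\rho\delta$, and define
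$$h=\Big\lceil\frac t{\lfloor n/20\rfloor}\Big\rceil,\qquad q_1=h^2+\Big\lceil\frac{hk}{20}\Big\rceil,\qquad q_2=q-q_1,\qquad g=t\rho-nq_2.$$
We have $1\le t/n\le s_0+1$ and $20t/n\le h\le20t/n+2$. Thus $h$ is bounded in terms of $s_0$, and
$$tk/n+1<q_1\le tk/n+\delta/4.$$
Also $g=(tm-nq)+(nq_1-tk)$ and $|tm-nq|<m\le n$. It follows that
$$0<g<n(\delta/4+1),\qquad0<q_2/\rho\le s_0+1,\qquad(g+t)/\rho\le2\delta/3.\tag{7}$$
Write $g=g_1+\dots+g_t$, with the $g_i$ differing by at most one. Then $g_i+1\le\rho$.

### 6.2. The remaining directions

Let $I\subset U_2^*\otimes U_3^*$ consist of the forms vanishing at all $b(z)\otimes c(z)$. Let $N_z\subset I^*$ be the image of $b(z)\otimes U_3+U_2\otimes c(z)$. Fix a subspace $B_0\subset U'_2$ of dimension $q_1$.

**Lemma 10.** *There is a linear map $\theta:I^*\to B_0$ such that $\sum_{i\le t}a_i\otimes\theta(N_{z_i})$ has dimension $tk$ for general $a_i$ and $z_i$.*

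*Proof.* Take a reduced divisor $Z=\zeta_1+\dots+\zeta_h$, and write $b_i=b(\zeta_i)$ and $c_i=c(\zeta_i)$. Since $2h<\delta$, the vectors $b_i$ and their derivatives $\dot b_i$ extend to a basis of $U_2$. The same holds for $c_i,\dot c_i$ in $U_3$.

The space $T=\sum(b_i\otimes U_3+U_2\otimes c_i)$ has annihilator $H^0(M(-Z))^{\otimes2}$. By projective normality, this maps onto $H^0(M^2(-2Z))$. Hence the kernel of $T\to I^*$ is spanned by the vectors $b_i\otimes c_i$ and $\dot b_i\otimes c_i+b_i\otimes\dot c_i$.

The monomials of $T$ other than $b_i\otimes c_i$ and $\dot b_i\otimes c_i$ are therefore independent in $I^*$. Each $N_{\zeta_i}$ is spanned by $k$ of them. The only shared monomials are the $b_i\otimes c_j$ with $i\ne j$, and each of these belongs to two spaces.

Let $\theta$ send the shared monomials to distinct basis vectors of $B_0$. List the other monomials space by space, and send them cyclically to $\lceil hk/20\rceil\ge k$ further basis vectors. Each $\theta(N_{\zeta_i})$ is then spanned by $k$ basis vectors, and each basis vector lies in at most $20$ of these spaces.

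Choose $z_1,\dots,z_t$ among the $\zeta_i$, using each at most $\lfloor n/20\rfloor$ times. Every basis vector of $B_0$ is paired with at most $n$ general vectors $a_i$, so the sum is direct. Semicontinuity finishes the proof. ∎

### 6.3. Choosing the points

Grade $V'$ by the number of factors taken from the $U'_i$. Let $J=\ker\pi$. Then $J^*$ is a graded quotient of $V'$. It equals $I^*$ in degree zero and agrees with $V'$ in degrees at least two. Fix $0\ne\gamma\in U'_3$, and identify $B_0$ with $B_0\otimes\gamma\subset J^*$.

Choose homogeneous rank-one tensors whose classes form a basis of a complement of $B_0$ in the positive-degree part of $J^*$. Next choose a basis of $I^*$ represented by rank-one tensors $b\otimes c$, and for each of them take the point
$$(b-\theta(b\otimes c))\otimes(c+\gamma).$$
Together these are $\dim J-q_1$ points, independent in $J^*$. The quotient of $J^*$ by their span is $B_0$, and the induced map $I^*\to B_0$ is $\theta$. Use them as points $y_i$ with $i>t$. The space $\mathcal W$ of forms vanishing at them fits into an exact sequence
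$$0\to B_0^*\to\mathcal W\xrightarrow{\pi}H^0(\mathcal E)\to0.$$

There remain $e-q_2$ points, and $e-q_2>g+t$ by (7). Give them the form $y(z,\epsilon^2x)$. The first $t$ have general parameters $(z_i,x_i)$. For each $i\le t$, take $g_i$ *companions*, with the same $z_i$ and general parameters $x'$. The other parameters are general. All these parameters, together with the $a_i$, range over an irreducible variety.

### 6.4. The limit system

Split the exact sequence and write
$$F=F_0+\epsilon^{-2}F_1+\epsilon^{-3}F_2.$$
Here $\pi F_0$ has degree zero in $x$, $\pi F_1$ has degree one, and $F_2\in(\mathbb C^n\otimes B_0)^*$. We take three sets of consequences of (4) and let $\epsilon\to0$.

**(i)** The function $F(y(z,\epsilon^2x))$ tends to $\pi F_0+\pi F_1$. Its values and its derivatives in $z$ and $x$ give the scroll problem for $\mathcal E$.

**(ii)** Differentiate $a_i\cdot F$ at the $i$th point along $U_2$ and $U_3$, and multiply by $\epsilon^3$. In the limit, $F_2$ vanishes on $a_i\otimes\theta(N_{z_i})$.

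**(iii)** Put $\Phi(x)=(a_i\cdot F)(y(z_i,\epsilon^2x))$. For each companion $x'$ of the $i$th point, (4) gives
$$\epsilon^{-1}\big(\Phi(x')-\Phi(x_i)-d\Phi_{x_i}(x'-x_i)\big)=0.$$
The affine-linear part of $\Phi$ cancels here. In the limit, the quadratic part of $(a_i\cdot F_2)(y(z_i,\cdot))$ vanishes at $x'-x_i$.

System (i) involves only $F_0$ and $F_1$, while (ii) and (iii) involve only $F_2$. By semicontinuity, it suffices to bound their generic solution spaces separately.

**Systems (ii) and (iii).** By Lemma 10, (ii) has rank $tk$. Specialize $x'-x_i=(\beta,\gamma,0,\dots,0)$ with $\beta\in B_0$. Then (iii) says that $F_2(a_i\otimes\beta)=0$, and $\beta$ is arbitrary for each companion.

The images of the spaces $a_i\otimes B_0$ span $(\mathbb C^n\otimes B_0)/\sum a_i\otimes\theta(N_{z_i})$, because $t\ge n$. They satisfy the symmetry hypothesis of Lemma 6, because the pairs $(a_i,z_i)$ are general. The solution space therefore has dimension
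$$\max(0,nq_1-tk-g)=\max(0,nq-tm).$$

**System (i).** We construct a configuration for which the only solution is zero. Take a semistable bundle $\mathcal B$ of rank $\rho$ and degree $q_2>0$, and then general $(a_i,z_i)$. Since $\deg(\mathcal A\otimes\mathcal B)=-g<0$, (E2) shows that
$$H^0(\mathcal B)^n\to\bigoplus_{i\le t}\mathcal B_{z_i},\qquad F\mapsto\big((a_i\cdot F)(z_i)\big)_i,$$
is injective. Its cokernel has dimension $g$. Apply Lemma 6 to the images of the summands in this cokernel. For general subspaces $\Xi_i\subset\mathcal B_{z_i}$ of dimension $g_i$, no nonzero $F$ satisfies $(a_i\cdot F)(z_i)\in\Xi_i$ for all $i$.

It remains to realize these data as in (5). Choose further general vectors $\xi_i\in\mathcal B_{z_i}$. Let $\mathcal B_1\supset\mathcal B$ be obtained by allowing simple poles at $z_i$ with residues in $\mathbb C\xi_i\oplus\Xi_i$. We claim that $\mu_{\max}(\mathcal B_1)<\delta-1$.

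To see this, use (E3) to embed $\mathcal B$ in $M_0^{\oplus\rho}$, isomorphically at the $z_i$, where $M_0$ is a line bundle of degree $\lfloor s_0\rfloor+3$. Specialize the $g+t$ pole directions cyclically to the coordinate directions. The specialized bundle embeds in a sum of line bundles of degree at most $s_0+4+2\delta/3<\delta-1$, by (7). The claim follows from (E1).

Since $\mu_{\min}(\mathcal E)\ge\delta$, (E3) gives an embedding $\mathcal B_1\subset\mathcal E$ that is an isomorphism at the $z_i$. It degenerates simply at $e-q_2-g-t$ other points, each of which determines a scroll point.

At $z_i$ we have $\mathcal E/\mathcal B\cong\mathbb C\xi_i\oplus\Xi_i$. Complete $\xi_i$ by a basis of $\Xi_i$, and use the dual basis to define the $i$th scroll point and its $g_i$ companions. For this configuration, the subsheaf in §4.3 is $\mathcal B$ and the spaces in (5) are our $\Xi_i$. The scroll problem thus has only the zero solution. The same holds for a general configuration with these numbers of companions, and such a configuration lies in our chart.

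This proves $B(n)$, and with it Proposition C and Theorem 1. ∎
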